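\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=magenta]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{mydef}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\g}{\mathsf{g}}
\newcommand{\f}{\mathsf{f}}
\newcommand{\Fr}{\mathsf{F}}
\newcommand{\A}{\mathsf{A}}
\newcommand{\G}{\mathsf{G}}
\newcommand{\B}{\mathsf{B}}
\newcommand{\W}{\mathsf{W}}
\newcommand{\en}{\mathsf{e}}
\newcommand{\St}{\mathsf{T}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Pc}{\mathcal{P}}
\newcommand{\Hc}{\mathcal{H}}
\newcommand{\Fc}{\mathcal{F}}
\newcommand{\Lc}{\mathcal{L}}
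\newcommand{\Jc}{\mathcal{J}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\indic}{\mathbf{1}}
\newcommand{\jp}[1]{\langle #1\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\ent}{ent}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\tr}{tr}

\title[Local equilibrium for Coulomb and Riesz flows]{Local equilibrium for Coulomb and Riesz flows and the incompressible Euler limit at positive temperature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We derive the incompressible Euler equation from Newtonian dynamics for a Coulomb gas at any fixed positive temperature in dimension $d\ge3$, and more generally for Riesz gases with $d\ge 2$, $d-2\le s<d$ and $s>0$. As in the work of Olla, Varadhan and Yau on short-range forces, the dynamics is perturbed by a weak noise conserving momentum and energy. Here the noise consists of random binary collisions, whose number per particle may diverge arbitrarily slowly. The interaction is not cut off, the kinetic energy is the usual one, and nothing is assumed about phase transitions.

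This is the critical quasineutral scaling, at which the optimal $N^{\frac sd-1}$ error in the commutator estimate for the modulated energy is of leading order. We identify this error with the stress tensor of the microscopic point process, and prove that along the dynamics the stress is a scalar pressure. The same argument applies to super-Coulomb gradient flows with noise at fixed microscopic temperature. For these, we prove relaxation to local equilibrium on the microscopic time scale and compute the correction of order $N^{\frac sd-1}$ to the mean-field limit.
\end{abstract}
\maketitle

\section{Introduction}
\subsection{Motivation}
Let $d\ge2$ and $0<s<d$. We consider the Riesz interaction $\g(x)=\frac1s|x|^{-s}$ and its periodic version $\g_\T$, the zero-mean function on $\T^d=\R^d/\Z^d$ with Fourier coefficients $\hat\g(k)$ for $k\ne0$. The value $s=d-2$ is the Coulomb case, that of the classical one-component plasma. Let $X_N=(x_1,\dots,x_N)$ be a configuration with empirical measure $\mu_N=\frac1N\sum_i\delta_{x_i}$. Its \emph{modulated energy} relative to a probability density $\mu$, and the derivative of this energy along a vector field $u$, are
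\begin{align}
\Fr_N(X_N,\mu)&\coloneqq\frac{N^{1-\frac sd}}2\int_{(\T^d)^2\setminus\triangle}\g_\T(x-y)\,d(\mu_N-\mu)^{\otimes2},\\
\A_N(X_N,\mu,u)&\coloneqq\frac{N^{1-\frac sd}}2\int_{(\T^d)^2\setminus\triangle}(u(x)-u(y))\cdot\nabla\g_\T(x-y)\,d(\mu_N-\mu)^{\otimes2},
\end{align}
where $\triangle$ is the diagonal. We have multiplied the usual quantities by $N^{1-\frac sd}$, so that the unit of energy is the interaction between neighbors. The sharp commutator estimate then reads
\begin{equation}\label{eq:old}
|\A_N(X_N,\mu,u)|\le C_u\big(\Fr_N(X_N,\mu)+C\big).
\end{equation}
Estimates of this kind go back to \cite{LS18,Ser20} and were extended in \cite{NRS22}. The optimal additive term was obtained by Rosenzweig and Serfaty \cite{RSa} for $s\ge d-2$, and by Hess-Childs, Rosenzweig and Serfaty \cite{HCRS25} for all $s$. This term cannot be removed, and it marks the limit of two main applications of \eqref{eq:old}.

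The first is the joint mean-field and quasineutral limit of the Newtonian system
\begin{equation}\label{eq:newton}
\dot x_i=v_i,\qquad \dot v_i=-\frac1{\varepsilon^2N}\sum_{j\ne i}\nabla\g_\T(x_i-x_j).
\end{equation}
Han-Kwan and Iacobelli \cite{HKI21} derived the incompressible Euler equation from \eqref{eq:newton} for cold initial data. After \cite{Ros23,RS25a}, this is known whenever $N^{\frac sd-1}/\varepsilon^2\to0$, and that condition is sharp for the statement proved there; see the survey \cite{Ros26}. In this regime, the thermal energy and the interaction between neighbors are both negligible compared with the energy of the flow. For a plasma at fixed density and temperature, observed on large scales of space and time, the three are comparable. This is the hydrodynamic scaling, and it is exactly the critical case $\varepsilon^2=N^{\frac sd-1}$.

The second is the mean-field limit of first-order flows. There \eqref{eq:old} gives the rate $N^{\frac sd-1}$, but says nothing about the term of that order or about the microscopic state of the particles.

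Our aim is to treat both problems. This requires computing the additive term in \eqref{eq:old} along the dynamics. We show that it is a pressure, which does no work against a divergence-free field. The main results are Theorems \ref{thm:euler} and \ref{thm:mf}.

\subsection{New commutator estimate}
Fix an inverse temperature $\beta\in(0,\infty)$. The \emph{modulated free energy} \cite{BJW19} of a law $f$ on $(\T^d)^N$ is
\[
\Hc_N(f,\mu)\coloneqq\frac1NH(f\,|\,\mu^{\otimes N})+\beta\,\E_f\Fr_N(X_N,\mu),
\]
where $H$ is relative entropy. It is minimized by the modulated Gibbs measure $Q_N^\mu\propto e^{-\beta N\Fr_N(\cdot,\mu)}\mu^{\otimes N}$ of \cite{RS25b}, and it exceeds its minimum by $\frac1NH(f\,|\,Q_N^\mu)$.

In Section \ref{ssec:stat}, we define the class $\Pc_m$ of stationary point processes on $\R^d$ with density $m$ and finite energy $\en(P)$ per unit volume. Each has a stress tensor $\St(P)$, which is the derivative of the energy under linear deformations, and a specific entropy $\ent(P)$ relative to the Poisson process. Set
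\[
\Fc_\beta(P)\coloneqq\beta\,\en(P)+\ent(P),\qquad \ff(\beta,m)\coloneqq\inf_{\Pc_m}\Fc_\beta .
\]
By scaling, $\ff(\beta,m)=m\,\ff_1(\beta m^{s/d})$ for a finite concave function $\ff_1$. The \emph{excess pressure}
\begin{equation}
p_\beta(m)\coloneqq\frac sd\,m^{1+\frac sd}\,\ff_1'(\beta m^{s/d})
\end{equation}
is therefore defined outside an at most countable set $\mathcal T_\beta$ of densities, which correspond to first-order phase transitions.

Let $(f_N^t)_{t\in[0,T]}$ be laws on $(\T^d)^N$, and let $\lambda_N$ be a probability measure on $[0,T]$. Draw $t\sim\lambda_N$, then $X_N\sim f_N^t$, and an independent uniform point $x\in\T^d$. Put $q=(t,x)$ and $L=N^{1/d}$, and let
\[
\Cc_N\coloneqq\sum_{i=1}^N\sum_{k\in\Z^d}\delta_{L(x_i+k-x)}
\]
be the microscopic configuration seen from $x$. If $(q,\Cc_N)$ converges in law to $(q,\Cc)$ for the vague topology, we call the conditional law $P_q$ of $\Cc$ given $q$ the \emph{local limit}.

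\begin{thm}\label{thm:comm}
Let $0<s<d$. Let $\mu$ and $u$ be smooth on $[0,T]\times\T^d$, with each $\mu^t$ a positive probability density. Suppose that $\E\,\Hc_N(f_N^t,\mu^t)\to\bar\Hc<\infty$. Then a local limit exists along a subsequence. Along any such subsequence, $P_q\in\Pc_{\mu(q)}$ almost surely, $\E\,\en(P_q)<\infty$, and
\begin{equation}\label{eq:new}
\limsup_{N\to\infty}\Big|\E\,\A_N(X_N,\mu^t,u^t)-\E\big[\nabla u(q):\St(P_q)\big]\Big|\le\frac{C_u}\beta\Big(\bar\Hc-\E\,\Fc_\beta(P_q)\Big),
\end{equation}
where $C_u>0$ depends only on $d,s,u$. If $\lambda_N$ does not depend on $N$, the right-hand side is at most $\frac{C_u}\beta\lim\frac1N\E\,H(f_N^t\,|\,Q_N^{\mu^t})$.
\end{thm}

The last bound has no additive constant, so it can be used in Gr\"onwall's lemma at the critical scale once the stress is known. We will show that the dynamics forces local limits to be mixtures of \emph{balanced} processes. These are the processes satisfying the integration by parts formula of a Gibbs measure for the position of one isolated particle (Definition \ref{def:bal}). Their stress is determined by the following variational principle.

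\begin{prop}\label{prop:var}
Suppose that $s\ge d-2$ and that $P\in\Pc_m$ is $\beta$-balanced. Then $P$ minimizes $\Fc_\beta$ on $\Pc_m$, and $\St(P)=-\frac sd\en(P)\,\mathbb I$. If $m\notin\mathcal T_\beta$, then $\St(P)=-p_\beta(m)\,\mathbb I$.
\end{prop}

\subsection{Proof method}
The overall scheme is Yau's relative entropy method \cite{Yau91}, in the form given to it for Hamiltonian systems by Olla, Varadhan and Yau \cite{OVY93}. From \cite{OVY93} we also take the two steps by which weak noise is exploited: the noise makes the velocities conditionally Maxwellian, and stationarity then constrains the positions. The work here lies in carrying this out for a singular force that is not integrable at infinity. There are three ingredients.

The first is the potential truncation of \cite{HCRS25}, which we use at a scale $\ell$ \emph{much larger} than the interparticle distance. Energy can be lost in a local limit, either by concentrating in rare regions or by escaping to large scales, and the lost energy may carry stress. The truncation splits $\g$ into a pointwise positive part and a positive definite part. Each kind of positivity controls one kind of loss, with constants independent of $\ell$. The lost stress is thus bounded by the lost energy, which is bounded by the relative entropy. We never need to prove that the energy density is uniformly integrable.

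The second is a surgery. A slightly sheared crystal is nearly balanced and has a nonscalar stress, so Proposition \ref{prop:var} cannot be proved by small displacements. We remove each particle with a slowly varying probability and refill the region with independent blocks of nearly minimal free energy. The new particles have a prescribed intensity, so the blocks do not interact on average with each other or with the exterior. This use of a prescribed intensity is borrowed from the theory of the uniform electron gas \cite{LLS18}.

The third concerns the Coulomb case, where the field of distant particles need not vanish in a local limit because of plasma oscillations. This field is locally constant. We eliminate it by using only observables that depend on differences of velocities, at the price of an unknown constant field in the balance equation. A constant field contributes nothing to the mean cost of the surgery.

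The static objects have precedents. The free energy functional and the local limits tagged by position come from Lebl\'e and Serfaty \cite{LS17}, and our energy is a variant of the two-point energy of \cite{Leb16}. For short-range forces, the variational principle goes back to Lanford and Ruelle \cite{LR69}, and the identification of stress with pressure is studied in \cite{Var91,OVY93,Uch00}. Gibbs equations for some long-range gases at equilibrium are proved in \cite{DHLM21,DV23}. We prove the static statements that we need directly.

\subsection{Applications}
We first consider \eqref{eq:newton} with $\varepsilon^2=N^{\frac sd-1}$, perturbed by elastic collisions between nearby particles. Each pair $\{i,j\}$ collides at rate $\gamma_Nc_{ij}$, where
\[
c_{ij}\coloneqq\frac{e^{-L|x_i-x_j|}}{n_i+n_j},\qquad n_i\coloneqq\sum_{l=1}^Ne^{-L|x_i-x_l|}.
\]
A collision leaves the positions unchanged and applies the map
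\begin{equation}\label{eq:coll}
R_{ij}^\omega:(v_i,v_j)\mapsto\big(v_i-((v_i-v_j)\cdot\omega)\omega,\ v_j+((v_i-v_j)\cdot\omega)\omega\big),
\end{equation}
with $\omega$ uniform on the unit sphere. Each particle thus collides at rate at most $\gamma_N$. Momentum and energy are conserved, so the process exists for all time. Note that $\beta$ does not enter the dynamics.

Let $M_w$ be the Gaussian law on $\R^d$ with mean $w$ and covariance $\beta^{-1}\mathbb I$. The local Gibbs state with velocity field $u$ is
\[
\Psi_N^u\coloneqq Q_N^1(dX_N)\prod_{i=1}^NM_{u(x_i)}(dv_i).
\]

\begin{thm}\label{thm:euler}
Let $d\ge2$, $d-2\le s<d$, $s>0$ and $\beta\in(0,\infty)$. Let $(u,\pi)$ be a smooth solution on $[0,T]\times\T^d$ of
\[
\partial_tu+u\cdot\nabla u+\nabla\pi=0,\qquad\dv u=0.
\]
Let $f_N^t$ be the law of the process \eqref{eq:newton}, \eqref{eq:coll} with $\varepsilon^2=N^{\frac sd-1}$, where $\gamma_N\to\infty$ and $\gamma_N=o(N^{1/d})$. If $H(f_N^0\,|\,\Psi_N^{u^0})=o(N)$, then
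\[
H(f_N^t\,|\,\Psi_N^{u^t})=o(N)\qquad\text{for all }t\in[0,T].
\]
In particular, $\frac1N\sum_i\delta_{(x_i^t,v_i^t)}$ converges weakly, in probability, to $dx\,M_{u^t(x)}(dv)$.
\end{thm}

To our knowledge, this is the first hydrodynamic limit for a Newtonian Coulomb system at fixed density and temperature, with or without noise. The theorem of \cite{OVY93} concerns short-range forces and the compressible equations. It requires a modified kinetic energy with bounded gradient, and a solution that stays away from phase transitions. Neither restriction appears here. Incompressibility is enforced by the long-range interaction, and no low Mach number limit is taken. The result holds at arbitrarily low temperature, where the equilibrium state is expected to be crystalline. The recent derivations of Vlasov equations with singular forces \cite{DJ26,NN26} concern the weakly coupled regime of fixed $\varepsilon$.

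Our second application is to the gradient flow with noise
\begin{equation}\label{eq:sde}
dx_i=-\frac1N\sum_{j\ne i}\nabla\g_\T(x_i-x_j)\,dt+\sqrt{2/\beta_N}\,dW_i,\qquad\beta_N\coloneqq\beta N^{1-\frac sd}.
\end{equation}
This is the temperature scaling of \cite{LS17,PS25}, in which energy and entropy compete at the microscopic scale. The invariant measure is $Q_N^1$, and the mean-field equation is
\begin{equation}\label{eq:mf}
\partial_t\mu=\dv(\mu\nabla\g_\T*\mu).
\end{equation}
As in \cite{BJW19,CRS23}, we work with \emph{entropy solutions} of the forward equation. These are weakly continuous curves of probability densities that solve $\partial_tf_N=\beta_N^{-1}\dv\big(f_N\nabla\log(f_N/Q_N^1)\big)$ in distributions and satisfy
\begin{equation}\label{eq:entsol}
H(f_N^t\,|\,Q_N^1)+\frac1{\beta_N}\int_0^t\!\!\int\Big|\nabla\log\frac{f_N^\tau}{Q_N^1}\Big|^2df_N^\tau\,d\tau\le H(f_N^0\,|\,Q_N^1).
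\end{equation}
They exist whenever the right-hand side is finite \cite{CRS23}.

\begin{thm}\label{thm:mf}
Let $d\ge2$, $d-2<s<d$ and $\beta\in(0,\infty)$. Let $\mu$ be a smooth positive solution of \eqref{eq:mf} on $[0,T]$ with unit mass. Let $f_N$ be entropy solutions with $H(f_N^0\,|\,Q_N^{\mu^0})=O(N)$, as is the case for $f_N^0=(\mu^0)^{\otimes N}$.
\begin{enumerate}
\item[(i)] Let $\lambda_N$ be uniform on an interval $I_N\subset[0,T]$ with $|I_N|\,N^{\frac{s+2-d}d}\to\infty$. For every local limit, $P_q$ almost surely minimizes $\Fc_\beta$ on $\Pc_{\mu(q)}$.
\item[(ii)] If $H(f_N^0\,|\,Q_N^{\mu^0})=o(N)$, then $H(f_N^t\,|\,Q_N^{\mu^t})=o(N)$ for all $t\in[0,T]$.
\item[(iii)] In the situation of (ii), suppose that $\{(t,x):\mu^t(x)\in\mathcal T_\beta\}$ has measure zero. Set $\xi_N^t\coloneqq N^{1-\frac sd}(\E\mu_N^t-\mu^t)$. If $\xi_N^0\to\xi^0$ in distributions, then $\xi_N^t\to\xi^t$ in distributions for all $t\in[0,T]$, where
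\begin{equation}\label{eq:corr}
\partial_t\xi=\dv\big(\xi\nabla\g_\T*\mu+\mu\nabla\g_\T*\xi\big)+\Delta\Big(\frac\mu\beta+p_\beta(\mu)\Big).
\end{equation}
\end{enumerate}
\end{thm}

The time $N^{-(s+2-d)/d}$ in (i) is the time needed to diffuse across one interparticle distance. For $d=1$ and $s=0$, it would be the relaxation time $1/N$ predicted by Dyson \cite{Dys62}. Thus (i) is an averaged, higher-dimensional form of Dyson's prediction. The one-dimensional proofs, starting with \cite{ESY11}, use a convexity that is absent here. As for (iii), corrections to the mean-field limit are known for bounded forces \cite{HCR25}, and sharp estimates for Riesz interactions with $\beta_N$ fixed are obtained in \cite{DGR26}. In those regimes the particles are locally independent in the limit. Here the full equation of state of the Riesz gas enters.

\begin{remark}
For a given $\mu$, the measure-zero assumption in (iii) holds for all but countably many $\beta$, since only countably many level sets of $\mu$ have positive measure. It holds for every $\beta$ if all level sets are null. Remark \ref{rem:init} gives initial data for which $\xi_N^0$ converges.
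\end{remark}

\subsection{Remaining questions}
We do not prove Theorem \ref{thm:euler} without noise. The collisions serve only to show that the velocities in a local limit are conditionally Maxwellian. For $\gamma_N=0$, this is a form of the ergodic hypothesis, which is open for short-range forces too.

The temperature in Theorem \ref{thm:euler} is constant in space. A variable temperature brings in the energy current, which is cubic in the velocities and is not controlled by the entropy.

The logarithmic case is not covered, because independent thinning then costs too much energy. In the sub-Coulomb case, Theorem \ref{thm:comm} holds, but finite energy no longer suffices to define the force in infinite volume. Finally, our arguments use compactness and give no rate.

\subsection{Organization of article}
Section \ref{sec:ME} introduces the truncation and the energy and stress of a stationary process. Section \ref{sec:comm} proves \eqref{eq:new}. Section \ref{sec:var} contains the surgery, which completes the proof of Theorem \ref{thm:comm} and gives Proposition \ref{prop:var}. Theorems \ref{thm:euler} and \ref{thm:mf} are proved in Sections \ref{sec:euler} and \ref{sec:mf}.

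\subsection{Notation}
We write $A\lesssim B$ for $A\le CB$, with subscripts indicating additional dependence of $C$. We set $\jp k=(1+|k|^2)^{1/2}$, $\hat a(k)=\int a(x)e^{-2\pi ik\cdot x}dx$, $B_r=B(0,r)$ and $\square_r=[-\frac r2,\frac r2)^d$. A configuration is identified with its counting measure, and $\Cc\setminus x=\Cc-\delta_x$. The Poisson process of intensity $\rho$ is $\Pi^\rho$. Inside $H(\cdot\,|\,\cdot)$, a random variable stands for its law. We use freely the chain rule, convexity, lower semicontinuity and data processing properties of $H$, and the entropy inequality $\E_f\Phi\le H(f\,|\,Q)+\log\E_Qe^\Phi$.

\section{The modulated energy}\label{sec:ME}
\subsection{Truncation of the potential}
Let $\psi$ be smooth, radial, positive on $B_{1/2}$ and zero elsewhere, and let $\phi=\psi*\psi$. By homogeneity, we can normalize $\psi$ so that $\g(z)=\int_0^\infty t^{-s}\phi(z/t)\frac{dt}t$. Following \cite{HCRS25}, for $\ell\ge1$ we set
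\[
\f_\ell(z)\coloneqq\int_0^\ell t^{-s}\phi(z/t)\frac{dt}t,\qquad \g_\ell\coloneqq\g-\f_\ell .
\]
We also use the weight $\mathsf m_\ell(k)\coloneqq|k|^{s-d}\jp{\ell k}^{-2d}$.

\begin{lemma}\label{lem:trunc}
The following hold, with constants independent of $\ell$.
\begin{enumerate}
\item[(a)] $0\le\f_\ell\le\g$, $\f_\ell$ vanishes outside $B_\ell$, and $\f_1\gtrsim\g$ on $B_{1/2}$. Moreover,
\[
|z||\nabla\f_\ell(z)|\lesssim\f_{2\ell}(z),\qquad z\cdot\nabla\f_\ell(z)=-s\f_\ell(z)-\ell^{-s}\phi(z/\ell).
\]
\item[(b)] $\g_\ell$ is smooth and $\g_\ell(0)=\phi(0)\ell^{-s}/s$. Its Fourier transform satisfies $0\le\hat\g_\ell\le\hat\g$ and is nonincreasing in $\ell$ and in $|k|$. We have $\hat\g_\ell(k)\gtrsim|k|^{s-d}$ for $|k|\le1/\ell$, and $\hat\g_\ell+|k||\nabla\hat\g_\ell|\lesssim_n|k|^{s-d}\jp{\ell k}^{-n}$ for all $n$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (a), note that $\phi$ is positive on $B_1$ and zero elsewhere, so $|z||\nabla\phi(z)|\lesssim\phi(z/2)$. The last identity is an integration by parts in $t$. For (b), use $\hat\g_\ell(k)=|k|^{s-d}\int_{\ell|k|}^\infty r^{d-s}\hat\phi(r)\frac{dr}r$, where $\hat\phi=\hat\psi^2$ is nonnegative, analytic and rapidly decreasing.
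\end{proof}

\subsection{Energy control}
We work on $\T_L=\R^d/L\Z^d$, with
\[
x_i'=Lx_i,\qquad \mu_L=\mu(\cdot/L),\qquad u_L=Lu(\cdot/L),\qquad \nu=\sum_i\delta_{x_i'}-\mu_L .
\]
Sums over $k$ run over $L^{-1}\Z^d\setminus\{0\}$, and $L$ is large compared with $\ell$. Let $\g_\ell^L(z)=\frac1N\sum_k\hat\g_\ell(k)e^{2\pi ik\cdot z}$, and define
\begin{gather*}
\Fr_N^\ell\coloneqq\frac1{2N}\iint_{x\ne y}\f_\ell(x-y)\,d\nu\,d\nu-\frac{\g_\ell(0)}2,\qquad \G_N^\ell\coloneqq\frac1{2N^2}\sum_k\hat\g_\ell(k)|\hat\nu(k)|^2,\\
\A_N^\ell\coloneqq\frac1{2N}\iint_{x\ne y}(u_L(x)-u_L(y))\cdot\nabla\f_\ell(x-y)\,d\nu\,d\nu,\qquad E_\ell\coloneqq-\nabla\g_\ell^L*\nu .
\end{gather*}

\begin{lemma}\label{lem:energy}
For fixed $\ell$, we have $\Fr_N=\Fr_N^\ell+\G_N^\ell+o(1)$, with a deterministic error. For some $C$ depending on $\|\mu\|_{L^\infty}$, the quantity $\Fr_N^+\coloneqq\Fr_N+C$ satisfies
\begin{equation}\label{eq:coer}
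1+\G_N^1+\frac1N\sum_{i\ne j}\f_1(x_i'-x_j')+\frac1N\int_{\T_L}|\nu|(B(z,1))^2dz\lesssim\Fr_N^+ .
\end{equation}
For $1\le r\le\ell$,
\begin{equation}\label{eq:far}
|\A_N-\A_N^\ell|\le C_u\big(\G_N^r+C_r\ell^{-2d}\Fr_N^+\big).
\end{equation}
If $s\ge d-2$, then for $j\in\{0,1\}$ and $R>0$,
\begin{equation}\label{eq:field}
\frac1N\int_{\T_L}\sup_{B(z,R)}|\nabla^jE_\ell|^2\,dz\lesssim_R\ell^{d-2-s-2j}\,\Fr_N^+ .
\end{equation}
\end{lemma}
\begin{proof}
Comparing Fourier coefficients gives $L^{-s}\g_\T(\cdot/L)=\f_\ell-\frac1N\int\f_\ell+\g_\ell^L$. Reinsert the diagonal in the energy of $\g_\ell^L$, and note that the Riemann sums $\g_\ell^L(0)$ converge to $\g_\ell(0)$. This proves the first claim. Taking $\ell=1$ and using that $\f_1*\mu_L$ is bounded, we control the first three terms of \eqref{eq:coer}. The third term bounds the number of pairs at distance less than $1/2$, and this bounds the fourth by a covering argument.

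Let $K(k)=2\pi ik\,\hat\g_\ell(k)$. Since $\hat\nu(0)=0$,
\[
\A_N-\A_N^\ell=\frac1{2N^2}\sum_{k,k'}L\hat u(p)\cdot\big(K(k')-K(k)\big)\hat\nu(k')\overline{\hat\nu(k)},\qquad p=L(k-k')\in\Z^d .
\]
We have $L|K(k)-K(k')|\lesssim|p|(\mathsf m_\ell(k)+\mathsf m_\ell(k'))$. This follows from the mean value theorem if $|k-k'|\le|k|/2$, and from $L|k|+L|k'|\lesssim|p|$ otherwise. Since $|k|,|k'|\ge1/L$, their ratio is at most $1+|p|$. Hence
\[
L|K(k)-K(k')|\lesssim|p|^{2d+1}\mathsf m_\ell(k)^{1/2}\mathsf m_\ell(k')^{1/2},
\]
and Cauchy--Schwarz gives $|\A_N-\A_N^\ell|\le C_uN^{-2}\sum_k\mathsf m_\ell|\hat\nu|^2$. Distinguishing $|k|\le1/r$ from $|k|>1/r$, we get $\mathsf m_\ell\lesssim\hat\g_r+C_r\ell^{-2d}\jp k^{-2d}$. The kernel with symbol $\jp k^{-2d}$ is bounded and decays exponentially, so its contribution is controlled by the last term of \eqref{eq:coer}. This proves \eqref{eq:far}.

If $s\ge d-2$, then $|k|^{2+2j}\hat\g_\ell(k)^2\lesssim_j\ell^{d-2-s-2j}\hat\g_1(k)$ for all $j\ge0$. Plancherel's theorem and Sobolev embedding give \eqref{eq:field}.
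\end{proof}

We record three consequences. First, $\frac1N\sum_{i\ne j}\f_\ell(x_i'-x_j')\lesssim_\ell\Fr_N^+$. Second, taking $r=\ell=1$ recovers \eqref{eq:old} for smooth $u$. Third, $\G_N^1\gtrsim L^{d-s}|p|^{s-d}|\hat\mu_N(p)-\hat\mu(p)|^2$ for $0<|p|\le L$. Therefore, if $\E\Fr_N$ is bounded, then
\begin{equation}\label{eq:weak}
\E\Big|\int a\,d(\mu_N-\mu)\Big|\to0\quad\text{uniformly for $a$ in compact subsets of }C(\T^d).
\end{equation}

\subsection{Stationary point processes}\label{ssec:stat}
Fix $m>0$. Let $\Cc$ be a stationary point process with law $P$, finite second moments and intensity $m_P$. Its pair measure $\rho_P$ is defined by $\E\sum_{x\ne y}a(x,y)=\iint a(x,x+z)\,dx\,\rho_P(dz)$, where the sum is over ordered pairs of distinct particles. The spectral measure $S$ of $\nu=\Cc-m$ is the Fourier transform of $\rho_P+m_P\delta_0-(2mm_P-m^2)dz$, so that $\E|\int a\,d\nu|^2=\int|\hat a|^2dS$. Testing with modulated bump functions shows that
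\[
\sup_kS(B(k,1))\lesssim m^2+\E\,\Cc(\square_1)^2 .
\]
Set
\begin{equation}\label{eq:eell}
\en_\ell(P)\coloneqq\frac12\Big(\int\f_\ell\,d\rho_P-(2mm_P-m^2)\int\f_\ell-m_P\,\g_\ell(0)\Big)=\en_1(P)+\frac12\int\widehat{(\f_\ell-\f_1)}\,dS .
\end{equation}
This is linear in $P$ and nondecreasing in $\ell$. We let $\en(P)$ be its limit as $\ell\to\infty$, and $\Pc_m$ the set of $P$ with $\en(P)<\infty$.

Let $P\in\Pc_m$. Then $P$ has no multiple points, as $\f_1(0)=\infty$. Also $S(\{0\})=0$, as $\int\f_\ell\to\infty$. Hence $r^{-d}\Cc(\square_r)\to m$ in $L^2$, and $m_P=m$. By Lemma \ref{lem:trunc} and dominated convergence,
\begin{equation}\label{eq:dom}
\int\f_2\,d\rho_P+\int\mathsf m_1\,dS\lesssim\en(P)+C_m,\qquad\lim_{\ell\to\infty}\int\mathsf m_\ell\,dS=0 .
\end{equation}
Define
\[
\St_\ell(P)\coloneqq\frac12\int z\otimes\nabla\f_\ell(z)\,\big(\rho_P(dz)-m^2dz\big)=\St_1(P)-\frac12\int(\mathbb I+k\otimes\nabla)(\hat\g_1-\hat\g_\ell)\,dS .
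\]
By \eqref{eq:dom}, $|\St_\ell(P)|\lesssim\en(P)+C_m$ uniformly in $\ell$, and $\St_\ell(P)$ has a limit $\St(P)$. If $P\in\Pc_m$ is a mixture of stationary laws, then by monotone convergence almost all of them lie in $\Pc_m$. By dominated convergence, $\St(P)$ is the average of their stresses.

The specific entropy is
\[
\ent(P)\coloneqq\lim_{r\to\infty}r^{-d}H\big(P|_{\square_r}\,\big|\,\Pi^m|_{\square_r}\big)\in[0,\infty].
\]
Relative entropy with respect to a Poisson process is nonnegative and superadditive over disjoint sets. Hence the limit exists, and it is unchanged if cubes are replaced by parallelepipeds of a fixed shape. In particular, $\ent$ is invariant under linear maps of determinant one.

The Poisson process has $\en=\ent=0$, so $-C_m\beta\le\ff(\beta,m)\le0$. Dilating a process from density $1$ to density $m$ multiplies $\en$ by $m^{1+s/d}$ and $\ent$ by $m$. This gives $\ff(\beta,m)=m\ff_1(\beta m^{s/d})$, and $\ff_1$ is concave as an infimum of affine functions.

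\begin{lemma}\label{lem:stress}
If $P$ minimizes $\Fc_\beta$ on $\Pc_m$, then $\St(P)=-\frac sd\en(P)\mathbb I$. If also $m\notin\mathcal T_\beta$, then $\frac sd\en(P)=p_\beta(m)$.
\end{lemma}
\begin{proof}
Let $A$ be symmetric and traceless, and let $P^\tau$ be the image of $P$ under $e^{\tau A}$. Up to a constant independent of $\tau$,
\[
\en(P^\tau)=\frac12\int\f_1(e^{\tau A}z)\,d\rho_P+\frac12\int\hat\g_1(e^{-\tau A}k)\,dS .
\]
By \eqref{eq:dom}, this is differentiable at $\tau=0$ with derivative $A:\St(P)$. The entropy does not depend on $\tau$, so the derivative vanishes. Thus the symmetric matrix $\St(P)$ is scalar. By Lemma \ref{lem:trunc} and \eqref{eq:dom},
\[
\tr\St_\ell(P)=-s\,\en_\ell(P)-\frac12\ell^{d-s}\int\hat\phi(\ell k)\,dS\longrightarrow-s\,\en(P).
\]
Finally, $\en(P)$ is a supergradient of $\ff(\cdot,m)$ at $\beta$, which gives the last claim.
\end{proof}

When $s\ge d-2$, the force is also defined. Let $F_\ell(x|\Cc)\coloneqq-\sum_{y\in\Cc}\nabla\f_\ell(x-y)$. The field $F_\ell-F_1$ is smooth and stationary, and for $\ell'>\ell$ and $j\ge0$,
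\[
\E|\nabla^j(F_{\ell'}-F_\ell)(0|\Cc)|^2\lesssim\int|k|^{2+2j}\hat\g_\ell^2\,dS\lesssim\int\mathsf m_\ell\,dS .
\]
Thus $F_\ell-F_1$ converges in $L^2(P;C^j(B_R))$ for all $j,R$, and almost surely along a subsequence of $\ell$. The set of configurations for which this subsequence converges is invariant under translations and under adding or removing finitely many points. On that set, we write $F$ for the limit of $F_\ell$. It satisfies $F(x|\Cc+\delta_y)=F(x|\Cc)-\nabla\g(x-y)$. For a mixture with integrable energy and bounded $m$, one subsequence serves for almost all components.

\section{Renormalized commutator estimate}\label{sec:comm}
We now prove Theorem \ref{thm:comm}, apart from its last sentence, which is proved in Section \ref{ssec:blocks}.

\emph{Step 1: the local limit.} Entropy is nonnegative, so $\E\Fr_N^+$ is bounded. By \eqref{eq:coer}, $\Cc_N(B_R)$ is bounded in $L^2$ for every $R$. This gives tightness, and convergence of the expectations of linear statistics. Translating $\Cc_N$ by $z$ amounts to moving $x$ by $z/L$, so $P_q$ is almost surely stationary. It suffices to prove \eqref{eq:new} along a further subsequence. We take $\ell$ and $r$ to be integers and assume that all limits in $N$ below exist.

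Fix a continuous, compactly supported $a\ge0$ with $\int a=1$. For a compactly supported function $b$, the sum $\frac1N\sum_{i\ne j}b(x_i'-x_j')$ is the average over $x$ of $\sum_{y\ne y'\in\Cc_N}a(y)b(y-y')$. If $b(q,z)\in[0,\infty]$ is lower semicontinuous and compactly supported, the portmanteau theorem gives
\begin{equation}\label{eq:fatou}
\liminf_{N\to\infty}\E\sum_{y\ne y'\in\Cc_N}a(y)\,b(q,y-y')\ge\E\int b(q,z)\,\rho_{P_q}(dz).
\end{equation}

\emph{Step 2: the lost energy.} By \eqref{eq:fatou}, the numbers
\[
\delta_\ell\coloneqq\lim_{N\to\infty}\E\frac1{2N}\sum_{i\ne j}\f_\ell(x_i'-x_j')-\frac12\E\int\f_\ell\,d\rho_{P_q},\qquad\bar\G_\ell\coloneqq\lim_{N\to\infty}\E\,\G_N^\ell
\]
are nonnegative. The other terms of $\Fr_N^\ell$ are at most linear in the configuration, so they converge to the corresponding terms of \eqref{eq:eell} with $m=\mu(q)$. By Lemma \ref{lem:energy},
\[
\bar\Fr\coloneqq\lim_{N\to\infty}\E\Fr_N=\E\,\en_\ell(P_q)+\delta_\ell+\bar\G_\ell .
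\]
By monotone convergence, $\E\,\en(P_q)\le\bar\Fr$, so $P_q\in\Pc_{\mu(q)}$ almost surely. Moreover,
\begin{equation}\label{eq:D}
\lim_{\ell\to\infty}(\delta_\ell+\bar\G_\ell)=D\coloneqq\bar\Fr-\E\,\en(P_q).
\end{equation}

\emph{Step 3: the lost stress.} If $y,y'$ are within bounded distance of $Lx$, then $u_L(y)-u_L(y')=\nabla u(q)(y-y')+O(|y-y'|/L)$. For fixed $\ell$, this error contributes $o(1)$ to $\E\A_N^\ell$. By Lemma \ref{lem:trunc}(a), there is $C_u$, independent of $\ell$, such that
\[
b_\pm(q,z)\coloneqq C_u\f_{2\ell}(z)\pm\nabla u(q):z\otimes\nabla\f_\ell(z)\ge\f_{2\ell}(z).
\]
Apply \eqref{eq:fatou} to $b_\pm$, with the value $+\infty$ at $z=0$. The terms involving the background converge as before. We obtain
\[
\limsup_{N\to\infty}\big|\E\A_N^\ell-\E[\nabla u(q):\St_\ell(P_q)]\big|\le C_u\delta_{2\ell}.
\]
By \eqref{eq:far}, $\limsup_N\E|\A_N-\A_N^\ell|\le C_u\bar\G_r+C_{u,r}\ell^{-2d}$. Let $\ell\to\infty$ and then $r\to\infty$. By \eqref{eq:D} and dominated convergence, the left-hand side of \eqref{eq:new} is at most $2C_uD$.

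\emph{Step 4: the entropy.} The law of $N$ independent points with density $\mu_L/N$ is $\Pi^{\mu_L}$ conditioned on an event of probability $\gtrsim N^{-1/2}$. Use superadditivity over $\lfloor L/r\rfloor^d$ disjoint cubes of side $r$, and average over their translates. This gives
\[
\E\,H\big(f_N^t\,|\,(\mu^t)^{\otimes N}\big)+O(\log N)\ge\lfloor L/r\rfloor^d\,H\big((q,\Cc_N|_{\square_r})\,\big|\,(q,\Cc_N^*)\big),
\]
where, given $q$, the configuration $\Cc_N^*$ is Poisson on $\square_r$ with intensity $\mu^t(x+\cdot/L)$. Relative entropy is jointly lower semicontinuous. Divide by $N$, let $N\to\infty$, and then let $r\to\infty$ using Fatou's lemma. We find
\[
\bar\Hc\ge\beta\bar\Fr+\E\ent(P_q)=\beta D+\E\,\Fc_\beta(P_q).
\]
Together with Step 3, this proves \eqref{eq:new}.\qed

\section{The variational principle}\label{sec:var}
\subsection{Thinning}
Write $\B(\sigma,\sigma')=\iint_{x\ne y}\g(x-y)\,d\sigma\,d\sigma'$ and $\B(\sigma)=\B(\sigma,\sigma)$. Let $Z$ be a finite random configuration whose intensity $\varrho_Z$ is bounded and compactly supported. Set
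\[
U(Z)\coloneqq\tfrac12\E\,\B(Z-\varrho_Z)=\tfrac12\E\,\B(Z)-\tfrac12\B(\varrho_Z),\qquad\Jc(Z)\coloneqq\beta U(Z)+H(Z\,|\,\Pi^{\varrho_Z}).
\]
We use the following elementary facts.
\begin{itemize}
\item Under independent superposition, $U$ is additive and $\Jc$ is subadditive.
\item Among Poisson processes $\Pi$, the entropy $H(Z\,|\,\Pi)$ is smallest for $\Pi=\Pi^{\varrho_Z}$.
\item If $Z$ consists of $n$ independent points with law $\sigma$, then $U(Z)=-\frac n2\B(\sigma)\le0$ and $\Jc(Z)\le C\log(2+n)$.
\end{itemize}
The last bound follows from Stirling's formula, in the form
\begin{equation}\label{eq:poi}
-\log\big(e^{-\lambda}\lambda^n/n!\big)\le\frac{(n-\lambda)^2}\lambda+C\log(2+n).
\end{equation}

Fix a nonzero $\theta_0\in C_c^\infty$, supported in the interior of $\square_1$, with values in $[0,1]$. Put $\theta=\theta_0(\cdot/R)$ and $\bar\theta=\theta/\int\theta$. The \emph{$\theta$-thinning} $Y$ of $\Cc$ is obtained by selecting each $x\in\Cc$ independently with probability $\theta(x)$. We let $M$ be its number of points. We write $\bar\theta^n$ for the law of the configuration formed by $n$ independent points with density $\bar\theta$.

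\begin{lemma}\label{lem:thin}
Let $\Cc$ have law $P\in\Pc_m$, and let $a$ be smooth. As $R\to\infty$,
\[
\Var\int a(x/R)\,dY=o(R^{d+s}),\qquad U(Y)=\en(P)\int\theta^2+o(R^d).
\]
\end{lemma}
\begin{proof}
The selection contributes $O(R^d)$ to the variance, which is acceptable since $s>0$. The remaining part is
\[
R^{2d}\int|\widehat{a\theta_0}(Rk)|^2dS\lesssim R^{d+s}\int\mathsf m_R\,dS=o(R^{d+s}).
\]
Next, let $K_R(z)=\int\theta(x)\theta(x+z)dx\big/\!\int\theta^2$. Then
\[
\frac{2U(Y)}{\int\theta^2}=\int\g K_R\,(d\rho_P-m^2dz)=\int\f_1K_R\,(d\rho_P-m^2dz)-m\g_1(0)+\int\hat\g_1*\hat K_R\,dS .
\]
We have $0\le K_R\le1$ and $K_R\to1$. Also $\hat K_R$ is a Schwartz approximate identity, so $\hat\g_1*\hat K_R\to\hat\g_1$ away from $0$. By \eqref{eq:dom}, it remains to check that $\hat\g_1*\hat K_R(k)\lesssim\mathsf m_1(k)$ for $R\ge1$. In the region $|k'|\ge|k|/2$, we use $\hat\g_1(k')\lesssim\mathsf m_1(k)$. In its complement, $\hat K_R(k-k')\lesssim|k|^{-d}\jp k^{-2d}$, and the integral of $\hat\g_1$ is $O(|k|^s)$.
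\end{proof}

Note that $\g*\bar\theta=R^{-s}a(\cdot/R)$ for a smooth function $a$, and $\B(\bar\theta)=O(R^{-s})$. The lemma therefore gives
\begin{equation}\label{eq:cov}
\Big|\Cov\Big(M,\int\g*\bar\theta\,dY\Big)\Big|+\B(\bar\theta)\Var M=o(R^d).
\end{equation}

\subsection{Blocks of nearly minimal free energy}\label{ssec:blocks}
\begin{lemma}\label{lem:block}
For all $m,\epsilon>0$, there are $r,\delta>0$ and a random configuration $Z$ in $\square_r$, with a deterministic number of points, such that
\[
\varrho_Z\le(1-\delta)m,\qquad\Jc(Z)\le r^d(\ff(\beta,m)+\epsilon).
\]
\end{lemma}
\begin{proof}
Choose $P\in\Pc_m$, then $\delta>0$ and $\theta_0\le1-2\delta$, so that $\beta\en(P)\int\theta_0^2+\ent(P)<\ff(\beta,m)+\epsilon$. Let $Y$ be the thinning at scale $R=r$, and let $n=\lceil(1+\delta)\E M\rceil$. Put $Y'=Y\indic_{M\le n}$ and $M'=M\indic_{M\le n}$. Let $Z$ consist of $Y'$ and $n-M'$ further independent points with density $\bar\theta$. We let $r\to\infty$.

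On $\{M>n\}$, we have $r^d\lesssim M\lesssim_\delta M-\E M$. By Lemma \ref{lem:thin},
\begin{equation}\label{eq:bad}
\E[M^2\indic_{M>n}]=o(r^{d+s}),\qquad\E[M\indic_{M>n}]=o(r^s).
\end{equation}
Hence, for large $r$,
\[
\varrho_Z\le m\theta+(n-\E M')\bar\theta\le(1+\delta+o(1))m\theta\le(1-\delta)m .
\]
Since $\g\ge0$ and $\g*\varrho_Y\lesssim r^{d-s}$,
\[
U(Y')\le U(Y)+\B(\varrho_Y-\varrho_{Y'},\varrho_Y)\le U(Y)+o(r^d).
\]
By \eqref{eq:bad}, the variance bounds behind \eqref{eq:cov} also hold for $Y'$ and $M'$. Conditioning on $Y'$, we get
\[
U(Z)\le U(Y')-\Cov\Big(M',\int\g*\bar\theta\,dY'\Big)+\tfrac12\B(\bar\theta)\Var M'\le\en(P)\int\theta^2+o(r^d).
\]
Convexity, data processing and the chain rule give
\[
H(Z\,|\,\bar\theta^n)\le\E\,H\big(\mathrm{Law}(Y|M)\,\big|\,\bar\theta^M\big)\le H(Y\,|\,\Pi^{m\theta})\le H\big(P|_{\square_r}\,\big|\,\Pi^m|_{\square_r}\big).
\]
Finally, $H(Z\,|\,\Pi^{\varrho_Z})\le H(Z\,|\,\Pi^{n\bar\theta})\le H(Z\,|\,\bar\theta^n)+O(\log r)$. The lemma follows on taking $r$ large.
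\end{proof}

As a first consequence, we obtain the expansion of the partition function (compare \cite{LS17}).

\begin{lemma}\label{lem:part}
For every smooth positive probability density $\mu$,
\[
\lim_{N\to\infty}\min_f\Hc_N(f,\mu)=\mathfrak F(\mu)\coloneqq\int_{\T^d}\ff(\beta,\mu(x))\,dx .
\]
\end{lemma}
\begin{proof}
We have $-C\le\min\Hc_N\le\Hc_N(\mu^{\otimes N},\mu)\le0$. Step 4 of Section \ref{sec:comm}, applied to $Q_N^\mu$, shows that the lower limit is at least $\mathfrak F(\mu)$.

For the upper limit, partition $\T^d$ into small cubes, and let $m_j$ be the infimum of $\mu$ on the $j$th cube. Tile the dilate of that cube by $L$, up to volume $o(N)$, with independent copies of the block of Lemma \ref{lem:block} for $m_j$. The difference between $\mu_L$ and the intensity of the blocks is nonnegative and has integer mass. Add independent points to make up this difference.

The resulting configuration has $N$ points and intensity $\mu_L$. For its symmetrized law $f$, the quantity $N\Hc_N(f,\mu)$ is at most the value of $\Jc$ computed with the kernel $L^{-s}\g_\T(\cdot/L)$. This kernel is positive definite and differs from $\g$ by $o(1)$ on bounded sets. By subadditivity, $\limsup\min\Hc_N$ is at most $\epsilon$ plus a Riemann sum for $\mathfrak F(\mu)$.
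\end{proof}

Since $\E\Fc_\beta(P_q)\ge\E\,\mathfrak F(\mu^t)$, Lemma \ref{lem:part} and dominated convergence in $t$ prove the last sentence of Theorem \ref{thm:comm}.

\subsection{Balanced processes}
From now on, $s\ge d-2$.

\begin{mydef}\label{def:bal}
A process $P\in\Pc_m$ is \emph{$\beta$-balanced} if there is a vector $E_*\in\R^d$ such that
\begin{equation}\label{eq:bal}
\E\sum_{x\in\Cc}\Big(\nabla a(x)+\beta a(x)\big(F(x|\Cc\setminus x)+E_*\big)\Big)\Phi(\Cc\setminus x)=0
\end{equation}
for every open ball $B$, every $a\in C_c^\infty(B)$, and every bounded measurable $\Phi$ that vanishes on configurations meeting $\bar B$.
\end{mydef}

The sum has at most one nonzero term. That term is integrable, because the other points stay at a fixed distance from the support of $a$.

\begin{remark}\label{rem:test}
Fix a smooth $\chi_0:\R\to[0,1]$ with $\chi_0(0)=1$ and $\chi_0=0$ on $[1,\infty)$. A \emph{test function for $B$} is a function of the form
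\[
\Phi(\Cc)=\chi_0\Big(\int a_0\,d\Cc\Big)\,\Gamma\Big(\int a_1\,d\Cc,\dots,\int a_n\,d\Cc\Big),
\]
where $\Gamma$ and the $a_j$ are smooth and compactly supported, and $a_0\ge\indic_{\bar B}$. It suffices to check \eqref{eq:bal} for these. Indeed, the monotone class theorem replaces $\Gamma$ by any bounded measurable function, and we then let $a_0\downarrow\indic_{\bar B}$. Countably many $B,a,\Phi$ suffice. Thus an identity of this form that holds against bounded functions of an additional random parameter holds conditionally on almost every value of the parameter.
\end{remark}

Let $P$ be $\beta$-balanced. Let $h(\cdot|\Cc)$ be the potential with $-\nabla h=F+E_*$, normalized so that the smooth function $h-\f_1*\Cc$ vanishes at the origin. For a finite measure $\sigma$, put
\[
\W(\sigma|\Cc)\coloneqq\tfrac12\B(\sigma)+\int h(x|\Cc)\,d\sigma(x).
\]

\begin{lemma}\label{lem:dlr}
Let $Y$ be the $\theta$-thinning of $\Cc$, and let $\Cc'=\Cc-Y$. Given $(\Cc',M)$, the law of $Y$ is proportional to $e^{-\beta\W(\cdot|\Cc')}\,\bar\theta^M$.
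\end{lemma}
\begin{proof}
Let $\mathfrak C_n$ be the reduced Campbell measure of order $n$. It is defined by
\[
\int\Psi\,d\mathfrak C_n=\E\sum_{x_1,\dots,x_n\in\Cc\text{ distinct}}\Psi\Big(x_1,\dots,x_n,\Cc-\sum_i\delta_{x_i}\Big).
\]
Disintegrate $\mathfrak C_1=\kappa_\Cc(dx)\mathsf Q(d\Cc)$, with $\kappa_\Cc$ locally finite. By \eqref{eq:bal}, for $\mathsf Q$-almost every $\Cc$, the measure $e^{\beta h(\cdot|\Cc)}\kappa_\Cc$ has zero gradient on every rational ball whose closure avoids $\Cc$. The measure $\kappa_\Cc$ does not charge $\Cc$, because there are no multiple points. Since $d\ge2$, the set $\R^d\setminus\Cc$ is connected. Hence $\kappa_\Cc$ is a multiple of $e^{-\beta h(x|\Cc)}dx$.

We obtain $\mathfrak C_n$ from $\mathfrak C_1$ by extracting $x_2,\dots,x_n$ from the configuration. The difference
\[
\W\Big(\sum_{i\ge1}\delta_{x_i}\,\Big|\,\Cc'\Big)-h\Big(x_1\,\Big|\,\Cc'+\sum_{i\ge2}\delta_{x_i}\Big)
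\]
does not depend on $x_1$. Therefore $e^{\beta\W}\mathfrak C_n$ is invariant under translations of $x_1$, and by symmetry under translations of each $x_i$. It is thus the product of Lebesgue measure on $(\R^d)^n$ with a measure in $\Cc'$. On $\{M=n\}$, the joint law of $\Cc'$ and the randomly ordered points of $Y$ is $\frac1{n!}\prod_i\theta(x_i)\prod_{y\in\Cc'}(1-\theta(y))\,\mathfrak C_n$. The lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:var}]
By Lemma \ref{lem:stress}, we only need to show that $\Fc_\beta(P)\le\ff(\beta,m)$. Fix $\epsilon\in(0,1)$, and let $r,\delta,Z$ be given by Lemma \ref{lem:block}. Take $\theta_0=1$ on $\square_{1-\epsilon}$, and let $R\to\infty$.

\emph{Step 1: the competitor.} Tile $\square_{(1-\epsilon)R}$, up to volume $o(R^d)$, with independent copies of $Z$. Let $n=\lceil(1-\delta)m\int\theta\rceil$. Adding independent points, we obtain a configuration $Z_R$ with exactly $n$ points and intensity $n\bar\theta$, such that
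\[
\Jc(Z_R)\le(1-\epsilon)^dR^d(\ff(\beta,m)+\epsilon)+o(R^d).
\]
For $j\ge n$, let $\tilde Y_j$ consist of $Z_R$ and $j-n$ independent points with density $\bar\theta$. For $j<n$, let $\tilde Y_j$ have law $\bar\theta^j$. In both cases, $\tilde Y_j$ has $j$ points and intensity $j\bar\theta$. The number
\[
J(j)\coloneqq\beta U(\tilde Y_j)+H(\tilde Y_j\,|\,\bar\theta^j)
\]
is at most $\Jc(Z_R)$ in the first case and at most $0$ in the second. By Lemma \ref{lem:thin}, $M\ge n$ with probability tending to one. Hence
\begin{equation}\label{eq:v1}
\E J(M)\le(1-\epsilon)^dR^d(\ff(\beta,m)+\epsilon)+o(R^d).
\end{equation}

The mean of $\W(\tilde Y_j|\Cc')$ for fixed $\Cc'$ is $\W(j\bar\theta|\Cc')+U(\tilde Y_j)$. By Lemma \ref{lem:dlr}, the conditional law of $Y$ minimizes $\beta\E\W+H(\cdot\,|\,\bar\theta^M)$. Comparing it with the law of $\tilde Y_M$ and taking expectations, we find
\begin{equation}\label{eq:v2}
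\beta\,\E\big[\W(Y|\Cc')-\W(M\bar\theta|\Cc')\big]+\E\,H\big(\mathrm{Law}(Y|\Cc',M)\,\big|\,\bar\theta^M\big)\le\E J(M).
\end{equation}
The integrability of the first term is shown in Step 3.

\emph{Step 2: the entropy.} By convexity and the chain rule, the second term of \eqref{eq:v2} is at least
\[
H(Y\,|\,\Pi^{m\theta})-H\big(M\,|\,\mathrm{Poisson}(\E M)\big).
\]
The subtracted term is $o(R^d)$, by \eqref{eq:poi} and Lemma \ref{lem:thin}. Since $Y=\Cc$ on $\square_{(1-\epsilon)R}$, we have $\liminf R^{-d}H(Y\,|\,\Pi^{m\theta})\ge(1-\epsilon)^d\ent(P)$.

\emph{Step 3: the energy.} Let $\nu=\Cc-m$ and $\sigma=Y-M\bar\theta$. Since $\sigma$ has zero mass,
\[
\W(Y|\Cc')-\W(M\bar\theta|\Cc')=\lim_{\ell\to\infty}\iint_{x\ne y}\f_\ell(x-y)\,d\nu\,d\sigma-\tfrac12\B(\sigma)-E_*\cdot\int x\,d\sigma .
\]
The limit holds in $L^1$, because $M\in L^2$ and $F_\ell-F_1$ converges in $L^2$, locally uniformly in space. The last term has mean zero, because $\E\sigma=0$. By Lemma \ref{lem:thin} and \eqref{eq:cov},
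\[
\tfrac12\E\,\B(\sigma)=U(Y)+o(R^d)=\en(P)\int\theta^2+o(R^d).
\]
Given $\Cc$, the mean of $\sigma$ is $\theta\nu-(\int\theta\,d\nu)\bar\theta$. Therefore
\[
\E\iint_{x\ne y}\f_\ell(x-y)\,d\nu\,d\sigma=\big(2\en_\ell(P)+m\g_\ell(0)\big)\int\theta-\frac1{\int\theta}\int\hat\f_\ell\,|\hat\theta|^2dS .
\]
As $0\le\hat\f_\ell\le\hat\g$, the last term is $O(R^d\int\mathsf m_R\,dS)=o(R^d)$, uniformly in $\ell$. The first term of \eqref{eq:v2} thus equals $\beta\en(P)\int(2\theta-\theta^2)+o(R^d)$.

Insert Steps 2 and 3 and \eqref{eq:v1} into \eqref{eq:v2}, and divide by $R^d$. Letting $R\to\infty$ and then $\epsilon\to0$ gives $\Fc_\beta(P)\le\ff(\beta,m)$.
\end{proof}

\section{Application: the incompressible Euler limit}\label{sec:euler}
We prove Theorem \ref{thm:euler}. In this section $\mu\equiv1$, and we write
\[
h_N(t)=\frac1NH(f_N^t\,|\,\Psi_N^{u^t}),\qquad\tilde v_i=v_i-u^t(x_i).
\]
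Constants may depend on $u,\pi,\beta,T$.

\subsection{Relative entropy bound}
We first note that
\begin{equation}\label{eq:rates}
\sum_jc_{ij}\big(1+L|x_i-x_j|\big)\lesssim1 .
\end{equation}
To see this, group the $x_j$ into cubes of side comparable to $1/L$, and use that $n_j$ is at least a constant times the number of particles in the cube of $x_j$.

The Gibbs measure $\Psi_N^0$, with zero velocity field, is preserved by the Hamiltonian flow and by each involution $R_{ij}^\omega$. After composition with the flow, the forward equation is an ordinary differential equation in $L^1$ with a bounded symmetric generator. The usual computation of the $H$-theorem gives
\begin{equation}\label{eq:Hthm}
H(f_N^t\,|\,\Psi_N^0)+\gamma_N\int_0^t\mathcal D(f_N^\tau)\,d\tau\le H(f_N^0\,|\,\Psi_N^0),
\end{equation}
where
\[
\mathcal D(f)\coloneqq\sum_{i<j}\iint c_{ij}\Big(\sqrt{f\circ R_{ij}^\omega}-\sqrt f\Big)^2d\omega\,dx\,dv .
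\]

\begin{lemma}\label{lem:relent}
The quantities $h_N(t)$, $\E\Fr_N$ and $\E\frac1N\sum_i|v_i|^2$ are bounded uniformly in $N$ and $t$, and $\int_0^T\mathcal D(f_N^t)dt=o(N)$. Moreover,
\begin{equation}\label{eq:relent}
h_N(t)\le\beta\int_0^t\E\Big[\A_N(X_N,1,u)-\frac1N\sum_i\nabla u(x_i):\tilde v_i\otimes\tilde v_i\Big]d\tau+o(1).
\end{equation}
\end{lemma}
\begin{proof}
The modulated free energy of the law of the positions is at most $h_N$, because $\min\Hc_N\le0$. Thus $\E\Fr_N$ is bounded at time zero. So is the mean kinetic energy, by the entropy inequality. Conservation of $\frac1{2N}\sum_i|v_i|^2+\Fr_N$ extends both bounds to all times. We have
\[
h_N(t)=\frac1NH(f_N^t\,|\,\Psi_N^0)-\beta\,\E\Lambda^t,\qquad\Lambda^t\coloneqq\frac1N\sum_i\Big(u^t(x_i)\cdot v_i-\frac12|u^t(x_i)|^2\Big).
\]
The bounds on $h_N$ and $\mathcal D$ now follow from \eqref{eq:Hthm} and $\gamma_N\to\infty$. We also get $h_N(t)\le h_N(0)-\beta\E(\Lambda^t-\Lambda^0)$.

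By \eqref{eq:rates}, the collisions contribute $O(\gamma_N/L)=o(1)$ to $\frac d{dt}\E\Lambda^t$. Since $\dv u=0$, we have $\frac1N\sum_iu(x_i)\cdot\dot v_i=-\A_N(X_N,1,u)$ between collisions. By the Euler equation,
\[
\frac{d\Lambda^t}{dt}=-\A_N(X_N,1,u)+\frac1N\sum_i\nabla u(x_i):\tilde v_i\otimes\tilde v_i-\frac1N\sum_i\nabla\pi(x_i)\cdot\tilde v_i .
\]
The last sum equals $\frac d{dt}\int\pi\,d(\mu_N-1)-\int(\partial_t\pi+u\cdot\nabla\pi)\,d(\mu_N-1)$. By \eqref{eq:weak}, its time integral tends to zero in mean.
\end{proof}

Fix $t_0\in(0,T]$, and let $\lambda_N$ be uniform on $[0,t_0]$. Until the end of Section \ref{ssec:pos}, expectations include the average over $q$. We mark each point of $\Cc_N$ with its velocity. For each $R$,
\begin{equation}\label{eq:mom}
\sup_N\E\Big[\Cc_N(B_R)^2+\sum_{y\in\Cc_N\cap B_R}|v_y|^2\Big]<\infty .
\end{equation}
Hence any subsequence has a further subsequence along which $q$ and the marked configuration converge in law to some $(q,\Cc,(v_y)_{y\in\Cc})$. Here marked configurations are tested against bounded continuous functions with compact support in space. We may also assume that Theorem \ref{thm:comm} applies, and that $\bar h=\lim\frac1{t_0}\int_0^{t_0}h_N$ exists. The limit is stationary given $q$, and $P_q\in\Pc_1$.

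\subsection{The velocities}
\begin{lemma}\label{lem:vel}
There are translation-invariant random variables $w\in\R^d$ and $\Theta>0$ such that, given $(q,\Cc,w,\Theta)$, the velocities are independent Gaussians with mean $w$ and covariance $\Theta\mathbb I$. Moreover,
\begin{equation}\label{eq:kin}
\limsup_{N\to\infty}\Big|\E\frac1N\sum_i\nabla u(x_i):\tilde v_i\otimes\tilde v_i\Big|\lesssim\bar h .
\end{equation}
\end{lemma}
\begin{proof}
\emph{Step 1: invariance under collisions.} Let $\Phi_{yy'}$ be a bounded continuous function of $q$, of $\omega$, of two points $y,y'$, and of the marked configuration in a ball $B_R$. Suppose that it vanishes unless $y,y'\in B_R$ and the number of nonzero terms $\Phi_{yy'}$ is bounded by a fixed constant. The latter can be arranged by a continuous cutoff in the number of points. Consider
\begin{equation}\label{eq:inv}
\E\sum_{y\ne y'\in\Cc_N}\int\big(\Phi_{yy'}\circ R_{yy'}^\omega-\Phi_{yy'}\big)\,d\omega .
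\end{equation}
The rates depend only on the positions. Changing variables and using Cauchy--Schwarz and \eqref{eq:rates}, we bound the contribution of pairs with $c_{ij}\ge\delta$ by
\[
\frac C{\delta N}\,\E\sum_{i<j}\iint c_{ij}\,|f_N^t\circ R_{ij}^\omega-f_N^t|\le\frac C\delta\Big(\frac{\E\,\mathcal D(f_N^t)}N\Big)^{1/2}\longrightarrow0 .
\]
If some pair in $B_R$ has $c_{ij}<\delta$, then $\int e^{-|y|}d\Cc_N\gtrsim_R1/\delta$. This has probability $O(\delta)$, by Markov's inequality. Hence \eqref{eq:inv} tends to zero. It follows that, given $(q,\Cc)$, the law of the velocities is invariant under every $R_{yy'}^\omega$. This holds first for almost every $\omega$, and then for all $\omega$ by continuity.

\emph{Step 2: Gaussian velocities.} The map $R_{yy'}^\omega$ exchanges the $\omega$-components of $v_y$ and $v_{y'}$. Composing over an orthonormal basis shows that the velocities are exchangeable. There are infinitely many of them. By de Finetti's theorem, they are conditionally independent with a common random law $\varpi$. This law is the limit of the empirical distributions in large cubes, so it is unchanged by translations and collisions. Thus $\varpi\otimes\varpi$ is almost surely invariant under every $R^\omega$. This means that, under $\varpi$, the coordinates in any orthonormal basis are independent.

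Bernstein's theorem \cite[XV.8]{Fel71} states that independent real variables whose sum and difference are independent are Gaussian with equal variance, possibly zero. Since $d\ge2$, the law $\varpi$ is Gaussian, with some mean $w$ and covariance $\Theta\mathbb I$, where $\Theta\ge0$.

\emph{Step 3: bounds on $w$ and $\Theta$.} Under $\Psi_N^{u^t}$, the $\tilde v_i$ are independent with law $M_0$, and independent of the positions. Let $\Phi\ge0$ depend on the particles in $\square_r$. Suppose that under $\Psi_N^{u^t}$, the mean of $e^\Phi$ given the positions is at most $K$. Apply the entropy inequality to the sum of the translates of $\Phi$ over $\lfloor L/r\rfloor^d$ disjoint cubes. This gives
\[
\limsup_{N\to\infty}\E\Phi\le r^d\bar h+\log K .
\]
First let $\Phi$ be $\log(1/\delta)$ times the indicator that $\square_r$ contains at least two points and that their velocities all differ by less than $\delta$. Then $K\lesssim1$. Letting $N\to\infty$, $\delta\to0$ and $r\to\infty$ in this order shows that $\Theta>0$ almost surely.

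Next take $\Phi=\frac\beta{4n}|\sum\tilde v_i|^2$, where the sum is over the $n$ particles in $\square_r$ and $\Phi=0$ if $n=0$. Then $K=2^{d/2}$. Fatou's lemma as $N\to\infty$ and then as $r\to\infty$ gives
\begin{equation}\label{eq:w}
\E|w-u(q)|^2\le\frac4\beta\bar h .
\end{equation}

\emph{Step 4: the kinetic stress.} The entropy inequality also gives
\[
\limsup_{N\to\infty}\E\frac1N\sum_i|\tilde v_i|^2\indic_{|\tilde v_i|>A}\le\frac4\beta\bar h+o(1)\qquad\text{as }A\to\infty .
\]
After a continuous cutoff at $|\tilde v_i|\sim A$, the expectation in \eqref{eq:kin} passes to the limit by \eqref{eq:mom}. Given $(q,w,\Theta)$, the process $\Cc$ still has intensity one. As $A\to\infty$, this limit therefore tends to $\E\big[\nabla u(q):\big((w-u(q))^{\otimes2}+\Theta\mathbb I\big)\big]$. The term with $\Theta$ vanishes since $\dv u=0$, and \eqref{eq:w} bounds the other.
\end{proof}

\subsection{The positions}\label{ssec:pos}
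\begin{lemma}\label{lem:pos}
Almost surely, $\St(P_q)$ is a multiple of the identity.
\end{lemma}
\begin{proof}
\emph{Step 1: the observable.} Fix $\epsilon>0$ and a unit vector $\kappa$. Choose $\vartheta,\zeta\in C_c^\infty(B_2)$ with $\vartheta\ge0$, $\int\vartheta=1$ and $\zeta\ge\indic_{B_1}$. With $\chi_0$ as in Remark \ref{rem:test}, set
\[
b_y\coloneqq\chi_0\Big(\sum_{y'\ne y}\zeta\Big(\frac{y-y'}\epsilon\Big)\Big),\qquad
\mathsf n_R\coloneqq R^{-d}\sum_y\vartheta(y/R)\,b_y,\qquad
\mathsf z_R\coloneqq R^{-d}\sum_y\vartheta(y/R)\,b_y\,e^{i\kappa\cdot v_y}.
\]
The weight $b_y$ and its derivatives vanish unless $y$ is at distance at least $\epsilon$ from all other points. Hence $\mathsf n_R$ and $\mathsf z_R$ are bounded, uniformly in $R\ge1$. Let $B$ be a ball, let $a\in C_c^\infty(B)$, let $\Phi$ be a test function for $B$, and let $\Gamma\in C_c^\infty(\R^2)$. Put $\Phi_x=a(x)\Phi(\Cc\setminus x)$ and
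\[
O_R\coloneqq\Gamma(\mathsf n_R,|\mathsf z_R|^2)\sum_{x\in\Cc}\Phi_x\,\mathrm{Im}\big(e^{i\kappa\cdot v_x}\,\overline{\mathsf z_R}\big).
\]
This is a bounded smooth local function. It depends on the velocities only through their differences, so $\sum_y\nabla_{v_y}O_R=0$. Moreover, $\nabla_{v_y}O_R$ is bounded, and it is nonzero only for a bounded number of points $y$, each at a fixed positive distance or more from all other points.

\emph{Step 2: stationarity.} Let
\[
\Lc=\sum_y\big(v_y\cdot\nabla_y+F_y\cdot\nabla_{v_y}\big),\qquad F_y=F(y|\Cc\setminus y).
\]
Let $\Lc_\ell$ be the same operator with $F_\ell$ in place of $F$. We claim that
\begin{equation}\label{eq:statio}
\E[\chi(q)\,\Lc O_R]=0\qquad\text{for all }\chi\in C_c^\infty((0,t_0)\times\T^d).
\end{equation}
In the variables $(x_i',v_i)$, the generator of \eqref{eq:newton} is $L\big(\Lc_\ell+\sum_iE_\ell(x_i')\cdot\nabla_{v_i}\big)$. The collisions contribute $O(\gamma_N)$ to the mean time derivative of $O_R$. Dynkin's formula, divided by $L$, gives
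\[
\E\Big[\chi(q)\Big(\Lc_\ell O_R+\sum_iE_\ell(x_i')\cdot\nabla_{v_i}O_R\Big)\Big]=O\Big(\frac{1+\gamma_N}L\Big)\longrightarrow0 .
\]
In the second term we may subtract the constant $E_\ell(Lx)$ from the field. By \eqref{eq:field} with $j=1$, that term is then $O(\ell^{-1})$ in mean, uniformly in $N$.

The function $\Lc_\ell O_R$ is continuous and local. Let $n$ be the number of points in a ball on which it depends, and let $V$ be the sum of their $|v_y|^2$. Since $|\nabla\zeta|\lesssim\zeta^{1/2}$, we have $|\nabla_yb_y|\lesssim_\epsilon\sqrt n$. It follows that $|\Lc_\ell O_R|\le C(n+\sqrt{nV})$. By \eqref{eq:mom} and H\"older's inequality, this is bounded in $L^{4/3}$, so we may let $N\to\infty$. Letting $\ell\to\infty$ then proves \eqref{eq:statio}.

\emph{Step 3: the limit $R\to\infty$.} Up to a term that is $O(1/R)$ in $L^1$, we have $\Lc\mathsf z_R=R^{-d}\sum_y\vartheta(y/R)\,\eta_y$, where
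\[
\eta_y=\Big(i\,b_y\,\kappa\cdot F_y+\sum_{y'\ne y}(v_{y'}-v_y)\cdot\nabla_{y'}b_y\Big)e^{i\kappa\cdot v_y},\qquad\E\sum_{y\in\square_1}|\eta_y|<\infty .
\]
Condition on $(q,\Cc,w,\Theta)$. Since $\sum_{y'\ne y}\nabla_{y'}b_y=-\nabla_yb_y$, the conditional mean of $\eta_y$ is
\[
i\kappa\cdot(b_yF_y+\Theta\nabla_yb_y)\,e^{i\kappa\cdot w-\Theta/2}.
\]
The $\eta_y$ are conditionally independent at distances larger than $4\epsilon$, and they are supported on an $\epsilon$-separated set. Truncating them and computing the variance shows that they may be replaced by their conditional means, with an error that tends to zero in $L^1$. By the ergodic theorem, the limits
\[
\mathsf n\coloneqq\lim_{R\to\infty}\mathsf n_R,\qquad J\coloneqq\lim_{R\to\infty}R^{-d}\sum_y\vartheta(y/R)\big(b_yF_y+\Theta\nabla_yb_y\big)
\]
exist and are translation invariant. The same replacement applies to $\mathsf z_R$ and $\Lc\mathsf n_R$. We obtain, in $L^1$,
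\[
\mathsf z_R\to\mathsf n\,e^{i\kappa\cdot w-\Theta/2},\qquad\Lc\mathsf z_R\to i\kappa\cdot J\,e^{i\kappa\cdot w-\Theta/2},\qquad\Lc\mathsf n_R\to0 .
\]
In particular, $\Lc|\mathsf z_R|^2\to0$, so the terms in which $\Lc$ acts on $\Gamma$ disappear. With $\alpha_x=\kappa\cdot(v_x-w)$, the identity \eqref{eq:statio} becomes
\[
\E\Big[\chi\,\Gamma(\mathsf n,\mathsf n^2e^{-\Theta})\,e^{-\Theta/2}\sum_x\Big(\mathsf n\sin\alpha_x\sum_yv_y\cdot\nabla_y\Phi_x+\Phi_x\cos\alpha_x\;\kappa\cdot(\mathsf nF_x-J)\Big)\Big]=0 .
\]
The conditional means of $\cos\alpha_x$ and $v_y\sin\alpha_x$ are $e^{-\Theta/2}$ and $\indic_{y=x}\Theta e^{-\Theta/2}\kappa$. Since $\kappa$ is arbitrary,
\begin{equation}\label{eq:bgy}
\E\Big[\chi\,\Gamma(\mathsf n,\mathsf n^2e^{-\Theta})\,e^{-\Theta}\sum_x\Big(\mathsf n\,\Theta\nabla a(x)+a(x)(\mathsf nF_x-J)\Big)\Phi(\Cc\setminus x)\Big]=0 .
\end{equation}

\emph{Step 4: conditioning.} On $\{\mathsf n>0\}$, the arguments of $\Gamma$ determine $\Theta$. By Remark \ref{rem:test}, on this event we may replace $\chi\Gamma\Phi$ in \eqref{eq:bgy} by any bounded measurable function of $(q,\Theta,\Cc\setminus x)$ that vanishes when $\Cc\setminus x$ meets $\bar B$.

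Removing one point changes finitely many $b_y$, and changes $F_y$ by a quantity that tends to zero as $|y|\to\infty$. It therefore leaves $\mathsf n$ and $J$ unchanged. We may thus condition \eqref{eq:bgy} on $q$, on $\Theta$, and on the values of $(\mathsf n,J)$ for all $\epsilon=1/j$, $j\ge1$. These variables are translation invariant, so the conditional law of $\Cc$ is almost surely in $\Pc_1$.

As $\epsilon\to0$, we have $\mathsf n\to1$ in $L^1$. Hence almost surely $\mathsf n>0$ for some $j$. For that $j$, \eqref{eq:bgy} says that the conditional law is $\Theta^{-1}$-balanced, with $E_*=-J/\mathsf n$. Its stress is scalar by Proposition \ref{prop:var}. The same then holds for the mixture $P_q$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:euler}}
Let $h(t)=\limsup_Nh_N(t)$, which is a bounded function. Fix $t_0$, and extract the subsequence above from one along which $h_N(t_0)\to h(t_0)$. By Lemma \ref{lem:pos} and $\dv u=0$, we have $\nabla u(q):\St(P_q)=0$. The entropy of the law of the positions relative to $Q_N^1$ is at most $Nh_N(t)$. Theorem \ref{thm:comm} therefore gives $\limsup|\E\A_N|\lesssim\bar h$. Combining this with \eqref{eq:kin}, \eqref{eq:relent} and Fatou's lemma, we get
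\[
h(t_0)\lesssim t_0\bar h\le\int_0^{t_0}h(t)\,dt ,
\]
with a constant independent of $t_0$. By Gr\"onwall's lemma, $h\equiv0$.

For the last assertion, let $a(x,v)$ be bounded and continuous. Under $\Psi_N^{u^t}$, Hoeffding's inequality shows that $\frac1N\sum_i\big(a(x_i,v_i)-\int a(x_i,\cdot)\,dM_{u^t(x_i)}\big)$ exceeds any fixed level with probability exponentially small in $N$. By the entropy inequality, it tends to zero in probability under $f_N^t$. We conclude by \eqref{eq:weak}.\qed

\section{Application: the correction to the mean-field limit}\label{sec:mf}
We prove Theorem \ref{thm:mf}. Let $u=-\nabla\g_\T*\mu$ and $\eta=\mu_N-\mu$, and write $\Hc_N(t)=\Hc_N(f_N^t,\mu^t)$.

\subsection{Modulated free energy bound}
We follow the computation of \cite{BJW19}, except that our $\mu$ solves the equation without diffusion. Put
\[
\Lambda=\beta_N\,\g_\T*\mu+\log\mu,\qquad u_N=-\frac{\nabla\Lambda}{\beta_N}=u-\frac{\nabla\log\mu}{\beta_N},\qquad\mathsf w_i=\nabla_{x_i}\log\frac{f_N}{Q_N^\mu}.
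\]
Then $\nabla_{x_i}\log(f_N/Q_N^1)=\mathsf w_i+\nabla\Lambda(x_i)$. For smooth $a(t,x)$, the forward equation gives
\begin{equation}\label{eq:lin}
\frac d{dt}\E\int a\,d\mu_N=\E\int(\partial_ta+u_N\cdot\nabla a)\,d\mu_N-\frac1{N\beta_N}\E\sum_i\nabla a(x_i)\cdot\mathsf w_i .
\end{equation}
For a smooth vector field $b$, integration by parts gives
\begin{equation}\label{eq:ibp}
\frac1N\E\sum_ib(x_i)\cdot\mathsf w_i=\beta\,\E\A_N(X_N,\mu,b)-\E\int\Big(\frac{\dv(b\mu)}\mu+\beta_N\,\g_\T*\dv(b\mu)\Big)d\eta .
\end{equation}
To justify \eqref{eq:ibp}, cut off the $\epsilon$-neighborhood of each diagonal $\{x_i=x_j\}$ and let $\epsilon\to0$. The derivative of the cutoff along $(b(x_i))_i$ is bounded uniformly in $\epsilon$, and $\E|x_i-x_j|^{-s}<\infty$ by \eqref{eq:entsol}.

Now
\[
\Hc_N(f_N,\mu)=\Hc_N(f_N,1)-\E\int\Lambda\,d\mu_N+\frac{\beta_N}2\int\g_\T*\mu\,d\mu .
\]
Apply \eqref{eq:entsol} to the first term and \eqref{eq:lin} to the second. After integration from time zero, the following inequality holds:
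\[
\frac d{dt}\Hc_N\le-\frac1{N\beta_N}\E\sum_i|\mathsf w_i|^2+\frac1N\E\sum_iu_N(x_i)\cdot\mathsf w_i-\E\int\Big(\frac{\partial_t\mu}\mu+\beta_N\,\g_\T*\partial_t\mu\Big)d\eta .
\]
Use \eqref{eq:ibp} with $b=u_N$, and note that $\partial_t\mu+\dv(u_N\mu)=-\Delta\mu/\beta_N$. The last two terms then sum to
\[
\beta\,\E\A_N(X_N,\mu,u_N)+\E\int\Big(\g_\T*\Delta\mu+\frac{\Delta\mu}{\beta_N\mu}\Big)d\eta .
\]
By \eqref{eq:old} and Gr\"onwall's lemma, $\Hc_N(t)$ is bounded uniformly in $N$ and $t$. Using \eqref{eq:weak} and the smooth convergence $u_N\to u$, we arrive at
\begin{equation}\label{eq:diss}
\Hc_N(t)+\frac{L^{s+2-d}}\beta\int_0^t\E\frac1N\sum_i\Big|\frac{\mathsf w_i}L\Big|^2d\tau\le\Hc_N(0)+\beta\int_0^t\E\A_N(X_N,\mu,u)\,d\tau+o(1).
\end{equation}

\subsection{Proof of Theorem \ref{thm:mf}}
\emph{Part (i).} By \eqref{eq:diss} and the assumption on $I_N$, the $\lambda_N$-average of $\E\frac1N\sum_i|\mathsf w_i/L|^2$ tends to zero. Let $B$, $a$ and $\Phi$ be as in Remark \ref{rem:test}, and let $\chi$ be continuous. Integrating by parts in $x_i'$, we get
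\[
\E\Big[\chi(q)\sum_{y\in\Cc_N}\Big(\nabla a(y)+\beta a(y)\big(F_\ell(y|\Cc_N\setminus y)+E_\ell(Lx+y)\big)\Big)\Phi(\Cc_N\setminus y)\Big]\longrightarrow0 .
\]
Indeed, the terms left out involve $\mathsf w_i/L$, $\nabla\log\mu_L$ and $\f_\ell*\nabla\mu_L$, and the last two are $O_\ell(1/L)$. By \eqref{eq:field} with $j=0$, the contribution of $E_\ell$ is $O(\ell^{(d-2-s)/2})$, uniformly in $N$. The remaining expression is a continuous local function, with at most linear growth in the number of points. Let $N\to\infty$ and then $\ell\to\infty$. By Remark \ref{rem:test}, $P_q$ is almost surely $\beta$-balanced with $E_*=0$. Proposition \ref{prop:var} gives (i).

\emph{Part (ii).} Let $h(t)=\limsup_N\frac1NH(f_N^t\,|\,Q_N^{\mu^t})$. By Lemma \ref{lem:part}, $h(t)=\limsup_N\Hc_N(t)-\mathfrak F(\mu^t)$. Let $b$ be a smooth vector field with $\dv b=0$ almost everywhere on $\{\mu\in\mathcal T_\beta\}$. We apply Theorem \ref{thm:comm}, part (i) and Lemma \ref{lem:stress}, with $\lambda_N$ uniform on $[0,t]$. This gives
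\begin{equation}\label{eq:press}
\limsup_{N\to\infty}\Big|\int_0^t\Big(\E\A_N(X_N,\mu,b)+\int_{\T^d}p_\beta(\mu)\dv b\Big)d\tau\Big|\le C_b\int_0^th\,d\tau .
\end{equation}
The field $b=u$ is admissible. Indeed, $\mu\dv u=-(\partial_t+u\cdot\nabla)\mu$ vanishes almost everywhere on each level set of $\mu$, and $\mathcal T_\beta$ is countable.

Let $\mathsf X^t$ be the flow of $u$. Then $\mathfrak F(\mu^t)=\int\ff_1\big(\beta(\mu^t\circ\mathsf X^t)^{s/d}\big)\,d\mu^0$. Since $\ff_1$ is locally Lipschitz,
\[
\mathfrak F(\mu^t)-\mathfrak F(\mu^0)=-\beta\int_0^t\!\!\int_{\T^d}p_\beta(\mu)\dv u .
\]
Subtracting this from \eqref{eq:diss} and using \eqref{eq:press}, we find $h(t)\le h(0)+C\int_0^th$. As $h(0)=0$, it follows that $h\equiv0$.

\emph{Part (iii).} Now \eqref{eq:press} holds for every smooth $b$, with right-hand side zero. Insert \eqref{eq:ibp} with $b=\nabla a$ into \eqref{eq:lin}, and subtract the equation for $\mu$. We obtain
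\[
\frac d{dt}\int a\,d\xi_N=\int\big(\partial_ta+u\cdot\nabla a+\g_\T*\dv(\mu\nabla a)\big)d\xi_N+\frac1\beta\E\int\Delta a\,d\mu_N-\E\A_N(X_N,\mu,\nabla a).
\]
The operator $a\mapsto-\g_\T*\dv(\mu\nabla a)$ is elliptic, with positive principal symbol $4\pi^2\mu(x)|k|^2\hat\g(k)$. By G\aa rding's inequality, the equation $\partial_ta+u\cdot\nabla a+\g_\T*\dv(\mu\nabla a)=0$ has a unique smooth solution on $[0,t]$ for any smooth terminal datum $a^t$. For this solution,
\[
\int a^t\,d\xi_N^t\longrightarrow\langle\xi^0,a^0\rangle+\int_0^t\!\!\int_{\T^d}\Big(\frac\mu\beta+p_\beta(\mu)\Big)\Delta a .
\]
This is the dual formulation of \eqref{eq:corr}.\qed

\begin{remark}\label{rem:init}
Let $f_N^0=Q_N^{\mu^0}$, and suppose that $\{\mu^0\in\mathcal T_\beta\}$ has measure zero. By Lemma \ref{lem:part}, the right-hand side of \eqref{eq:new} with $\lambda_N=\delta_0$ vanishes, and the local limits minimize $\Fc_\beta$. Since $\mathsf w_i=0$ at time zero, \eqref{eq:ibp} gives
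\[
\int\g_\T*\dv(b\mu^0)\,d\xi_N^0\longrightarrow-\int_{\T^d}p_\beta(\mu^0)\dv b .
\]
Every smooth function of mean zero has the form $\g_\T*\dv(b\mu^0)$. Hence $\xi_N^0$ converges, and these data satisfy the initial conditions of Theorem \ref{thm:mf}(ii) and (iii).
\end{remark}

\end{document}
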